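\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\Bord}{\mathrm{Bord}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cs}{\mathbin{\#}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
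\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\title{Reflection positivity without factorization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The partition function of a unitary topological field theory is reflection positive, and it factorizes over disjoint unions.
We study invariants of closed manifolds that are only assumed to be reflection positive.
Their state spaces can be infinite-dimensional, bordisms can act by unbounded operators, and the invariant need not be an average of field theories.
Our main result is that mapping class groups nevertheless act through finite-dimensional representations.
This limits what any such invariant can detect.
In dimension four, once the Euler term is fixed, reflection positive invariants separate exactly those spin manifolds that finite gauge theories separate.
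In dimension three, they are profinitely continuous under Dehn surgery, which excludes every non-constant continuous function of the hyperbolic volume.
We also show that every irreducible dagger functor from the bordism category to Hilbert spaces is a charged sector of a finite-dimensional unitary field theory.
\end{abstract}

\tableofcontents

\section{Reflection positive invariants}

Let $\Bord_d$, $d\geq 2$, be the category of closed oriented smooth $(d-1)$-manifolds and oriented bordisms.
Reflecting a bordism makes it a dagger category, and a unitary topological quantum field theory (TQFT) is a symmetric monoidal dagger functor from $\Bord_d$ to finite-dimensional Hilbert spaces.
Stehouwer and Steinebrunner \cite{SS} separate a dagger structure into an anti-involution and a notion of positivity, and use this to single out the unitary TQFTs among all TQFTs.
Here we go in the other direction: we keep the positivity and give up the remaining axioms.

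A complex-valued diffeomorphism invariant $\zeta$ of closed oriented $d$-manifolds is \emph{reflection positive} if the matrix
\[
    \big(\zeta(\overline{W_i}\cup_\Sigma W_j)\big)_{i,j}
\]
is positive semidefinite whenever $W_1,\dots,W_m$ have the same boundary $\Sigma$.
The manifolds bounding $\Sigma$ then span a Hilbert space $\calH(\Sigma)$, on which the mapping class group $\Mod(\Sigma)=\pi_0\mathrm{Diff}^+(\Sigma)$ acts unitarily.
Freedman, Kitaev, Nayak, Slingerland, Walker and Wang \cite{FKNSWW} asked how much of the topology of manifolds survives such a positivity requirement.
The same condition is the basic axiom for gravitational path integrals \cite{MM,CDMW}, where wormholes spoil the factorization $\zeta(M\sqcup N)=\zeta(M)\zeta(N)$.

If $\zeta$ does factorize, then it is the partition function of a unitary TQFT, by work of McNamara and Wang \cite{MW}.
Following Coleman \cite{Coleman}, one would like to reduce to this case by diagonalizing the operators $-\sqcup M$, thereby writing $\zeta$ as an average of TQFTs.
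These operators are unbounded, however, and the reduction can fail in every dimension (Example \ref{ex:no-ensemble}).
There is then no $C^*$-category to which one could apply the Doplicher--Roberts theorem.

The purpose of this paper is to show that a strong form of finite-dimensionality holds anyway.

\begin{thm}\label{thm:main}
Let $\zeta$ be any reflection positive invariant and $\Sigma$ any closed $(d-1)$-manifold.
There is a $\Mod(\Sigma)$-invariant orthogonal decomposition
\[
    \calH(\Sigma)=\bigoplus_{1\leq n<\infty}\calH_n
\]
such that $\Mod(\Sigma)$ generates a von Neumann algebra of type $\mathrm I_n$ on each non-zero $\calH_n$.
In particular, $\calH(\Sigma)$ is a direct integral of finite-dimensional representations.
If $W$ bounds $\Sigma$ and has components $W_n\in\calH_n$, then
\[
    \sum_n n\,\|W_n\|^2\leq \zeta\big((\overline W\cup_\Sigma W)\sqcup(\Sigma\times S^1)\big).
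\]
\end{thm}

When all bordisms act by bounded operators, one can recover the monoidal structure as well.
In the next statement $\Hilb$ is the category of all Hilbert spaces and bounded operators.

\begin{thm}\label{thm:functors}
Let $F\colon\Bord_d\to\Hilb$ be an irreducible dagger functor, not assumed to be monoidal.
Then there are a unitary TQFT $\calZ$, a compact group $G$ acting on $\calZ$, and an irreducible representation $\rho$ of $G$ such that $F$ is unitarily isomorphic to $\Hom_G(\rho,\calZ(-))$.
In particular every $F(\Sigma)$ is finite-dimensional.
\end{thm}

The main use of Theorem \ref{thm:main} is to determine what reflection positive invariants can see.
We call an invariant of $4$-manifolds \emph{normalized} if there is a $\lambda>0$ with $\zeta(M\cs S^2\times S^2)=\lambda\,\zeta(M)$ for all connected $M$.
This fixes the Euler term, and it does not force $\zeta$ to factorize or to be an average of TQFTs.
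We write $\widehat G$ for the profinite completion of a group $G$.

\begin{thm}\label{thm:four}
Let $M$ and $N$ be closed connected oriented $4$-manifolds that admit spin structures.
The following are equivalent.
\begin{enumerate}
    \item Every normalized reflection positive invariant agrees on $M$ and $N$.
    \item The Euler theory and all finite gauge theories (Example \ref{ex:gauge}) agree on $M$ and $N$.
    \item We have $\chi(M)=\chi(N)$, and there are spin structures and isomorphisms $\widehat{\pi_1M}\cong\Pi\cong\widehat{\pi_1N}$ for which $M$ and $N$ are spin bordant over $BQ$, for every finite continuous quotient $Q$ of $\Pi$.
\end{enumerate}
If in (3) the manifolds are spin bordant over $B\Pi$, with $\Pi$ regarded as a discrete group, then all reflection positive invariants agree on $M$ and $N$, normalized or not.
\end{thm}

For instance, every finitely presented group is the fundamental group of the boundary of a $5$-dimensional spin $2$-handlebody.
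Two such boundaries are separated by some reflection positive invariant if and only if they differ in their Euler characteristics or in the profinite completions of their fundamental groups.

In dimension three the restriction takes the form of a continuity property.

\begin{thm}\label{thm:three}
Let $\zeta$ be a reflection positive invariant of $3$-manifolds and $L\subset M$ a framed link with $k$ components.
The value of $\zeta$ on the $(1/n_1,\dots,1/n_k)$-surgery along $L$ extends to a continuous function of $(n_1,\dots,n_k)\in\widehat\Z^k$.
If moreover $\zeta(M)=f(\operatorname{Vol}M)$ for all closed hyperbolic $M$ and a continuous $f\colon(0,\infty)\to\C$, then $\zeta$ is constant on connected manifolds.
\end{thm}

Thus $e^{-c\operatorname{Vol}}$ with $c\neq0$ cannot be made reflection positive, whatever values one assigns to non-hyperbolic and disconnected manifolds.

Several earlier results are close to ours.
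Assuming factorization, Colafranceschi, Dong, Marolf and Wang \cite{CDMW} obtain type I algebras from a trace inequality, and \cite{MW} combines this with the theorem of Doplicher and Roberts \cite{DR}.
The idea of exchanging two copies of the boundary comes from there, and Theorem \ref{thm:functors} extends the reconstruction of \cite{MW} to arbitrary irreducible functors.
The moment problem that obstructs Coleman's argument is discussed in \cite{JM,DILY}.
On the topological side, the null vectors of \cite{FKNSWW} rule out the detection of $s$-cobordant $4$-manifolds, while Calegari, Freedman and Walker \cite{CFW} prove that the universal pairing in dimension three has no null vectors.
Reutter \cite{Reutter} shows that semisimple $4$-dimensional TQFTs only see stable diffeomorphism classes.
Reutter and Schommer-Pries \cite{RSP} prove a converse under finiteness hypotheses, which in dimension four amount to a finite fundamental group.
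Gripaios and Randal-Williams \cite{GRW} show that TQFTs do not detect the Milnor sphere, and Corollary \ref{cor:milnor} extends this to reflection positive invariants.

We do not obtain a complete answer in every dimension.
In particular we do not know whether the word ``normalized'' can be deleted from condition (1) of Theorem \ref{thm:four} for all $M$ and $N$.

\section{States on dagger categories}

The proof of Theorem \ref{thm:main} uses nothing about manifolds, so we work in the following generality.

\begin{defn}
A \emph{rigid dagger category} is a $\C$-linear symmetric monoidal category $\calC$ with duals, equipped with an antilinear dagger such that $(f\otimes g)^\dagger=f^\dagger\otimes g^\dagger$ and the coherence isomorphisms are unitary.
A \emph{state} on $\calC$ is a linear map $\zeta\colon\End(1)\to\C$ with $\zeta(v^\dagger v)\geq0$ for all objects $X$ and all $v\colon1\to X$.
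We let $\calH(X)$ be the Hausdorff completion of $\Hom(1,X)$ for the pairing $\langle v,w\rangle=\zeta(v^\dagger w)$.
\end{defn}

A vector $v$ is \emph{null} if $\|v\|=0$.
Morphisms preserve null vectors, because $\|fv\|^2=\langle v,f^\dagger fv\rangle\leq\|v\|\,\|f^\dagger fv\|$.
A general morphism gives only a densely defined operator, but a unitary automorphism of $X$ extends to a unitary operator on $\calH(X)$.

\begin{ex}
The linearization $\C\Bord_d$ is a rigid dagger category, and its states are the reflection positive invariants.
Mapping cylinders are unitary, which gives the action of $\Mod(\Sigma)$ on $\calH(\Sigma)$.
\end{ex}

\begin{ex}\label{ex:gauge}
Let $d=4$.
The \emph{Euler theory} is the invariant $2^{\chi(M)}$.
For a finite group $Q$ and a character $\omega\colon\Omega_4^{\Spin}(BQ)\to U(1)$, the \emph{finite gauge theory} is the factorizing invariant given on connected manifolds by
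\[
    \calZ_{Q,\omega}(M)=\frac1{2|Q|}\sum_{\sigma}\ \sum_{\varphi\colon\pi_1M\to Q}\omega[M,\sigma,\varphi],
\]
where $\sigma$ runs over the spin structures of $M$.
These are generalized Dijkgraaf--Witten theories \cite{FQ,RSP}.
They are reflection positive, since the gluing formula expresses $\calZ_{Q,\omega}(\overline W\cup_\Sigma W')$ as a sum of terms $\overline{\psi_W(b)}\psi_{W'}(b)$ over the fields $b$ on $\Sigma$, with positive weights.
They are normalized with $\lambda=1$, and the Euler theory is normalized with $\lambda=4$.
\end{ex}

The next example shows that Theorem \ref{thm:main} cannot be proved by averaging over TQFTs.

\begin{ex}\label{ex:no-ensemble}
Write $(t)_k=t(t-1)\cdots(t-k+1)$.
Let $\phi\colon\C[t]\to\C$ be a linear functional with $\phi((t)_k\,\overline q q)\geq0$ for all $k\geq0$ and all polynomials $q$, and set $\zeta(M)=\phi(t^{|\pi_0M|})$.
We claim that $\zeta$ is reflection positive.
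A manifold $W_i$ with boundary $\Sigma$ has some number $c_i$ of closed components, and it determines a partition $P_i$ of $\pi_0\Sigma$.
Using $t^{|P|}=\sum_{R\geq P}(t)_{|R|}$, where $R$ runs over the coarsenings of $P$, we find
\[
    \Big\|\sum_ia_iW_i\Big\|^2=\sum_R\phi\big((t)_{|R|}\,\overline{q_R}\,q_R\big)\geq0,
    \qquad q_R=\sum_{i\,:\,P_i\leq R}a_it^{c_i}.
\]

Now put $\phi(1)=1$, $\phi(t)=3/2$ and $\phi(t^2)=19/8$.
The matrices $\big(\phi((t)_kt^{i+j})\big)_{0\leq i,j\leq m}$ with $k+2m\leq2$ are positive definite.
In each of the finitely many such matrices with $k+2m=n$, the number $\phi(t^n)$ occurs only in the last diagonal entry, with coefficient $1$.
Choosing $\phi(t^n)$ large enough, by induction on $n$, makes all of them positive definite.
For $T=S^{d-1}\times S^1$ the resulting invariant satisfies
\[
    \zeta(T\sqcup T)-3\zeta(T)+2\zeta(\emptyset)=-\tfrac18 .
\]
For a TQFT this expression equals $(r-1)(r-2)\geq0$, where $r=\dim\calZ(S^{d-1})$.
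Hence $\zeta$ is not an average of TQFTs, nor a pointwise limit of averages.
For $d=4$ it is normalized.
\end{ex}

\section{Finite-dimensionality from positivity}

For an object $X$ let $c\colon1\to X\otimes X^*$ be the coevaluation, and let $e\colon X\otimes X^*\to1$ be the evaluation precomposed with the symmetry.
In $\Bord_d$ both $c^\dagger c$ and $ee^\dagger$ are the manifold $\Sigma\times S^1$, so Theorem \ref{thm:main} is a special case of the following.

\begin{thm}\label{thm:type-one}
Let $\zeta$ be a state on a rigid dagger category and let a group $\Gamma$ act on an object $X$ by unitary automorphisms.
Then $\calH(X)=\bigoplus_{1\leq n<\infty}\calH_n$, where $\calH_n$ is invariant and $\Gamma$ generates a von Neumann algebra of type $\mathrm I_n$ on $\calH_n$ if the latter is non-zero.
For $v\colon1\to X$ with components $v_n$ we have
\[
    \sum_nn\,\|v_n\|^2\leq\|v\otimes c\|\,\|v\otimes e^\dagger\|.
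\]
\end{thm}

\begin{proof}
Let $\pi$ be the representation of $\Gamma$ on $\calH(X)$.
On $K=\calH(X\otimes X\otimes X^*)$ there are two commuting unitary representations $\pi_1$ and $\pi_2$, acting on the first and second tensor factor.
Let $\calN$ be the von Neumann algebra generated by $\pi\oplus\pi_1\oplus\pi_2$ on $\calH(X)\oplus K\oplus K$.
The three summands are normal representations of $\calN$, which we denote by the same letters, and $\pi_1(\calN)$ commutes with $\pi_2(\calN)$.

Fix $v\colon1\to X$, let $\sigma$ be the symmetry of $X\otimes X$, and consider the vectors
\[
    \xi=v\otimes c,\qquad\eta=(\sigma\otimes\id)(v\otimes e^\dagger)
\]
in $K$.
The snake identity gives $\eta^\dagger(a\otimes b\otimes\id)\xi=v^\dagger bav$ for all endomorphisms $a,b$ of $X$.
Therefore
\begin{equation}\label{eq:swap}
    \langle\eta,\pi_1(a)\pi_2(b)\xi\rangle=\langle v,\pi(ba)v\rangle
\end{equation}
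for $a,b$ in the linear span of $\Gamma$.
Both sides are ultraweakly continuous in $a$ and in $b$ separately, so \eqref{eq:swap} holds for all $a,b\in\calN$.

Suppose that $z\in\calN$ is a central projection and that $(e_{ij})_{1\leq i,j\leq m}$ are matrix units in $\calN$ with $\sum_ie_{ii}=z$.
The operator
\[
    T=\sum_{i,j}\pi_1(e_{ij})\pi_2(e_{ji})
\]
is self-adjoint and $T^2=\pi_1(z)\pi_2(z)$, so $\|T\|\leq1$.
By \eqref{eq:swap},
\begin{equation}\label{eq:flip}
    \langle\eta,T\xi\rangle=\sum_{i,j}\langle v,\pi(e_{jj})v\rangle=m\,\|\pi(z)v\|^2 .
\end{equation}

Let $z_n$ be the central projection onto the type $\mathrm I_n$ part of $\calN$, and put $z_\infty=1-\sum_{n<\infty}z_n$.
The algebra $z_\infty\calN$ has no finite type I summand, so it contains $m\times m$ matrix units with sum $z_\infty$ for every $m$ \cite[Chapter V]{Takesaki}.
Then \eqref{eq:flip} gives $m\|\pi(z_\infty)v\|^2\leq\|\xi\|\|\eta\|$ for every $m$, and hence $\pi(z_\infty)v=0$.
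Since $\calN$ does not depend on $v$ and the vectors $v$ are dense, $\pi(z_\infty)=0$.
We set $\calH_n=\pi(z_n)\calH(X)$.

Finally let $T_n$ be the operator $T$ for $z=z_n$ and $m=n$.
The $T_n$ are supported on the mutually orthogonal projections $\pi_1(z_n)$, so every finite sum of them is a contraction.
Summing \eqref{eq:flip} gives the inequality.
\end{proof}

We will use the theorem in the following form.

\begin{cor}\label{cor:profinite}
In the situation of Theorem \ref{thm:type-one}:
\begin{enumerate}
    \item An element of $\Gamma$ that acts trivially in every finite-dimensional unitary representation of $\Gamma$ acts trivially on $\calH(X)$.
    \item Let $\Lambda\subset\Gamma$ be a finitely generated subgroup that has finite image in every finite-dimensional unitary representation of $\Gamma$.
    Then its action on $\calH(X)$ extends to a strongly continuous representation of $\widehat\Lambda$.
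\end{enumerate}
\end{cor}

\begin{proof}
It suffices to treat one summand $\calH_n$.
There the von Neumann algebra is $M_n(C(\Omega))$, where $C(\Omega)$ is its centre and $\Omega$ is a compact Hausdorff space with a basis of clopen sets.
Each point of $\Omega$ gives an $n$-dimensional unitary representation of $\Gamma$, and this proves (1).

For (2), let $\Lambda_j$ be the intersection of the subgroups of $\Lambda$ of index at most $j$.
It has finite index.
Let $\Omega_j\subset\Omega$ be the closed set of points at which $\Lambda_j$ acts trivially.
By assumption $\bigcup_j\Omega_j=\Omega$.
By the Baire category theorem, every non-empty clopen set contains a non-empty clopen subset of some $\Omega_j$.
So if $p_j$ is the largest central projection on which $\Lambda_j$ acts trivially, the $p_j$ increase to $1$.
The representation of $\Lambda$ is therefore a direct sum of representations that factor through finite quotients.
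\end{proof}

\section{Dagger functors without a monoidal structure}

A dagger functor $F\colon\Bord_d\to\Hilb$ is \emph{irreducible} if it is non-zero and the only families of closed subspaces of the $F(\Sigma)$ preserved by all bordisms are $0$ and $F$.
Boundedness makes Schur's lemma available, and this restores factorization.

\begin{proof}[Proof of Theorem \ref{thm:functors}]
For a closed manifold $M$, the operators $F(\id_\Sigma\sqcup M)$ and their adjoints intertwine all bordisms.
The spectral projections of their real and imaginary parts therefore define subfunctors.
By irreducibility $F(\id_\Sigma\sqcup M)=\zeta(M)\id$ for a scalar $\zeta(M)$ independent of $\Sigma$, and $\zeta$ factorizes.

Extend $F$ to the additive completion $\calC$ of $\C\Bord_d$.
For $v\colon1\to Y$ we have
\[
    F(\id_X\otimes v)^\dagger F(\id_X\otimes v)=\zeta(v^\dagger v)\id_{F(X)} .
\]
Choosing $X$ with $F(X)\neq0$ shows that $\zeta$ is a state.
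A morphism $x\colon X\to Y$ has a mate $\hat x\colon1\to X^*\otimes Y$ with $x=(e\otimes\id_Y)(\id_X\otimes\hat x)$ and $\|\hat x\|^2=\zeta(\tr x^\dagger x)$.
With $\delta_X=\zeta(ee^\dagger)=\zeta(c^\dagger c)$, we obtain
\begin{equation}\label{eq:bound}
    \|F(x)\|^2\leq\delta_X\|\hat x\|^2 .
\end{equation}
The morphisms with $\hat x$ null form a tensor ideal that is closed under the dagger.
By \eqref{eq:bound}, $F$ factors through the quotient $\calC'$ by this ideal.

Since $\zeta$ factorizes, the computation that gave \eqref{eq:bound} also shows that $x\in\End(X)$ acts on $\calH(X^*\otimes X)$ with operator norm at most $\delta_X^{1/2}\|\hat x\|$.
Conversely $\hat x$ is the image under $x$ of a coevaluation, which has norm $\delta_X^{1/2}$.
So the operator norm on $\End_{\calC'}(X)$ is a $C^*$-norm equivalent to a Hilbert space norm.
A reflexive $C^*$-algebra is finite-dimensional, and thus so is $\End_{\calC'}(X)$.

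It follows that the completion $\calD$ of $\calC'$ under self-adjoint idempotents is a rigid symmetric tensor $C^*$-category with simple unit.
A non-zero projection $p$ has categorical dimension $\zeta(\tr p)=\|\hat p\|^2>0$, so there are no odd objects.
By the Doplicher--Roberts theorem \cite{DR}, $\calD$ is unitarily equivalent, as a symmetric monoidal category, to the finite-dimensional unitary representations of a compact group $G$.
The composite $\calZ\colon\Bord_d\to\calD\to\Hilb$ is a unitary TQFT with an action of $G$.
Finally $F$ extends to $\calD$, and semisimplicity gives
\[
    F\cong\bigoplus_\rho\Hom_G(\rho,\calZ(-))\otimes F(\rho).
\]
As $F$ is irreducible, exactly one $F(\rho)$ is non-zero, and it is one-dimensional.
\end{proof}

\section{Surgery on loops}

In this section $\zeta$ is an arbitrary reflection positive invariant of $4$-manifolds, and $L,M,N,Y$ are closed and connected.
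We abbreviate $S=S^2\times S^2$ and write $nS$ for the connected sum of $n$ copies.

\begin{defn}
We call $M$ and $N$ \emph{$\zeta$-equivalent} if $\zeta(L\cs M)=\zeta(L\cs N)$ for all $L$.
\end{defn}

The first lemma combines the null vectors of \cite{FKNSWW} with the handle cancellation used in \cite{Reutter}.

\begin{lem}\label{lem:cancel}
If $M\cs nS$ and $N\cs nS$ are $\zeta$-equivalent, then so are $M$ and $N$.
\end{lem}

\begin{proof}
Remove a ball from $M$ and from $N$, and let $y\colon\emptyset\to S^3$ be the difference of the resulting bordisms.
Let $V$ be the bordism out of $S^3$ obtained by attaching $2$-handles along a $0$-framed unlink with $n$ components.
Then $V^\dagger V=(S^3\times I)\cs nS$.
The hypothesis for $L=\overline M$ and $L=\overline N$ gives $\|Vy\|^2=0$.
The $2$-handles can be cancelled by $3$-handles, so $V$ has a left inverse and $y$ is null.
Pairing $y$ with punctured manifolds proves the claim.
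\end{proof}

In particular, stably diffeomorphic manifolds with the same Euler characteristic are $\zeta$-equivalent.
By \cite{Gompf} this includes all pairs that are related by an orientation-preserving homeomorphism.

Let $Y$ be spin with fundamental group $G$.
For $w\in G^k$, let $Y[w]$ be the result of surgery on disjoint loops representing $w_1,\dots,w_k$, framed so that the spin structure extends over the trace.
It has fundamental group $G/\ncl w$ and Euler characteristic $\chi(Y)+2k$, and it is spin bordant to $Y$ over $B(G/\ncl w)$.
Since homotopic loops in a $4$-manifold are isotopic, we have the following standard facts \cite[Chapter 5]{GS}.
\begin{itemize}
    \item[(S1)] $Y[w]$ is unchanged if an entry of $w$ is multiplied by a conjugate of another entry or of its inverse.
    \item[(S2)] $Y[w,1]=Y[w]\cs S$.
    \item[(S3)] If $Y=M\cs g(S^1\times S^3)$ with new generators $x_1,\dots,x_g$, and $a_i\in\pi_1M$, then $Y[x_1^{-1}a_1,\dots,x_g^{-1}a_g]=M$.
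\end{itemize}

We will express $\zeta(Y[w])$ as a matrix coefficient of a mapping class group.
To apply Corollary \ref{cor:profinite} we need a fact about automorphisms of free groups.
The conjugations in its proof are those used by Formanek and Procesi \cite{FP}.

\begin{lem}\label{lem:transvections}
Let $F'$ be a free group with a given basis, let $z_1,z_2,z_3$ be distinct basis elements, and let $F$ be generated by some of the others.
For $w\in F$ let $\alpha^i_w\in\Aut(F')$ send $z_i$ to $z_iw$ and fix the rest of the basis.
Then $\{\alpha^1_w\mid w\in F\}$ has finite image under every homomorphism $\rho\colon\Aut(F')\to U(n)$.
\end{lem}

\begin{proof}
The maps $\alpha^1,\alpha^2,\alpha^3$ are commuting homomorphisms from $F$, and permutations of the basis conjugate them into each other.
Let $J\subset\{1,2,3\}$ be non-empty, choose $j\in J$, and put $\alpha^J_w=\prod_{i\in J}\alpha^i_w$.
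Let $\beta$ send $z_i$ to $z_iz_j$ for $i\in J\setminus\{j\}$ and fix the rest of the basis.
Then $\alpha^j_w\beta=\beta\alpha^J_w$.
So $\alpha^J$ is conjugate to $\alpha^1$ by an element independent of $w$.

Let $K\subset U(n)^3$ be the closure of the image of $(\rho\alpha^1,\rho\alpha^2,\rho\alpha^3)$, and let $(X_1,X_2,X_3)$ lie in its Lie algebra.
Each sum $\sum_{i\in J}X_i$ is unitarily conjugate to $X_1$, so they all have the same squared Hilbert--Schmidt norm $a$.
The one- and two-element sets $J$ give $2\langle X_i,X_j\rangle=-a$ for $i\neq j$.
The three-element set then gives $a=3a-3a=0$.
Hence $K$ is finite.
\end{proof}

\begin{thm}\label{thm:continuity}
For every $L$, the function $w\mapsto\zeta(L\cs Y[w])$ on $G^k$ extends to a continuous function $f^Y_L$ on $\widehat G^k$.
\end{thm}

\begin{proof}
Let $A\subset Y$ be a regular neighbourhood of a wedge of circles with $\pi_1A=F*\langle y,y'\rangle$, where $F$ is a finitely generated free group that surjects onto $G$.
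Put $\Sigma=\partial A$ and write $L\cs Y=A\circ B$ with $B\colon\emptyset\to\Sigma$ and $A\colon\Sigma\to\emptyset$.

Let $V\colon\Sigma\to\Sigma'$ be obtained by attaching $2$-handles along a $0$-framed unlink $\mu_1,\dots,\mu_k$ in a ball.
Then $\Sigma'$ is a connected sum of copies of $S^1\times S^2$, and $\pi_1\Sigma'=\pi_1\Sigma*\langle c_1,\dots,c_k\rangle$, where $c_j$ is a meridian of $\mu_j$.
The bordism $V^\dagger$ attaches $2$-handles along the $c_j$.
The spin structure of $\Sigma$ extends over $V$ and induces one on $\Sigma'$.

By a theorem of Laudenbach, $\Mod(\Sigma')\to\Out(\pi_1\Sigma')$ is surjective and its kernel is generated by sphere twists.
This kernel acts simply transitively on the spin structures, so the stabilizer of our spin structure maps isomorphically onto $\Out(\pi_1\Sigma')$; see \cite{BBP}.
For $w\in F^k$ let $u_w$ be the element of this stabilizer that induces $c_j\mapsto c_jw_j$ and fixes $\pi_1\Sigma$.
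We claim that
\begin{equation}\label{eq:coefficient}
    A\circ V^\dagger\circ u_w\circ V\circ B=L\cs Y[w].
\end{equation}
View the $j$th new summand of $\Sigma'$ as a tube attached to $\Sigma$.
Up to sphere twists in these tubes, $u_w$ drags one end of the $j$th tube around a loop in $\Sigma$ that represents $w_j$.
In $V^\dagger u_wV$ the handles of $V^\dagger$ are therefore attached along knots in $\Sigma$ that represent $w_j^{-1}$ and have the $\mu_j$ as $0$-framed meridians.
Attaching $2$-handles to $\Sigma\times I$ along a knot and along its $0$-framed meridian has the effect of surgery on that knot in the interior \cite[Section 5.2]{GS}.
The framings are the spin framings because $u_w$ preserves the spin structure.
The identification of the outgoing boundary with $\partial A$ does not matter, since every diffeomorphism of $\partial A$ extends over $A$ \cite{LP}.
Reversing a loop does not change the surgery, so this proves \eqref{eq:coefficient}.

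We conclude that $\zeta(L\cs Y[w])=\langle VA^\dagger,u_wVB\rangle$ in $\calH(\Sigma')$.
Lemma \ref{lem:transvections} with $(z_1,z_2,z_3)=(c_j,y,y')$ shows that each of the $k$ commuting factors of $\{u_w\}$ has finite image in every finite-dimensional unitary representation of $\Mod(\Sigma')$.
By Corollary \ref{cor:profinite}, our function extends continuously from $F^k$ to $\widehat F^k$.
In each variable it is invariant under the kernel of $F\to G$, and hence under the closure of that kernel.
So it descends to $\widehat G^k$.
\end{proof}

In a profinite group we let $\ncl w$ denote the closed normal subgroup generated by $w$.
By continuity, (S1) shows that $f^Y_L(w)$ is unchanged when an entry of $w$ is multiplied by any element of the closed normal subgroup generated by the other entries.
Likewise (S2) gives $f^Y_L(w,1)=f^Y_{L\cs S}(w)$.
We can therefore perform Tietze moves with profinite words.

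\begin{lem}\label{lem:tietze}
Let $Y=M\cs g(S^1\times S^3)$ be spin, and let $w\in\widehat G^k$ be such that $\widehat{\pi_1M}\to\widehat G/\ncl w$ is an isomorphism.
Then $f^Y_{L\cs gS}(w)=\zeta(L\cs M\cs kS)$.
\end{lem}

\begin{proof}
Choose $a_i\in\widehat{\pi_1M}$ such that $r_i=x_i^{-1}a_i$ lies in $\ncl w$.
Both maps in $\widehat{\pi_1M}\to\widehat G/\ncl r\to\widehat G/\ncl w$ are surjective and the composite is injective, so $\ncl r=\ncl w$.
Hence
\[
    f^Y_{L\cs gS}(w)=f^Y_L(w,1,\dots,1)=f^Y_L(w,r)=f^Y_L(1,\dots,1,r)=f^Y_{L\cs kS}(r).
\]
If the $a_i$ are replaced by any elements of $\pi_1M$, the last expression equals $\zeta(L\cs M\cs kS)$ by (S3).
By continuity the same holds for $a_i\in\widehat{\pi_1M}$.
\end{proof}

For normalized invariants we can also let the number of loops tend to infinity.

\begin{lem}\label{lem:finite}
Suppose that $\zeta$ is normalized with constant $\lambda$, and let $M$ be spin with fundamental group $G$.
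For every $\varepsilon>0$ there is an open normal subgroup $U\subset\widehat G$ such that
\[
    \big|\zeta(M)-\lambda^{-k}\zeta(M[w])\big|<\varepsilon
\]
for all $k$ and all $w\in G^k$ whose entries map into $U$.
\end{lem}

\begin{proof}
Write $M=A\circ B$ as in the proof of Theorem \ref{thm:continuity}, with $L=S^4$.
Let $\calH_c\subset\calH(\Sigma)$ be the closed span of the connected bordisms.
For connected $W$ the vector $W\cs S-\lambda W$ is null.
For $x\in F$ let $P_x$ be $\lambda^{-1}$ times the cylinder $\Sigma\times I$ surgered along $x$.
The $P_x$ are symmetric and commute.
The moves (S1) and (S2) also hold relative to the boundary, and on the span of the connected bordisms they give
\[
    P_1=1,\qquad P_x^2=P_x,\qquad P_xP_{x'}P_{x^{-1}x'}=P_xP_{x'} .
\]
So the $P_x$ extend to commuting orthogonal projections on $\calH_c$.
For each character $\theta$ of the $C^*$-algebra they generate, the set $R=\{x\mid\theta(P_x)=1\}$ is a subgroup of $F$.

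Lift $w$ to $F^k$, and for $\nu\in\{0,1\}^k$ put $w^\nu=w_1^{\nu_1}\cdots w_k^{\nu_k}$.
We use the well-known random subproduct argument.
If $R$ does not contain all the $w_i$, let $i$ be the last index with $w_i\notin R$.
Of two words $w^\nu$ that differ only in $\nu_i$, at most one lies in $R$.
Testing on characters, we obtain
\[
    1-P_{w_1}\cdots P_{w_k}\leq2\cdot2^{-k}\sum_\nu(1-P_{w^\nu}).
\]
The double $D=B^\dagger B$ is spin with fundamental group $G$, and
\[
    \langle B,(1-P_x)B\rangle=\zeta(D)-\lambda^{-1}\zeta(D[x]).
\]
By Theorem \ref{thm:continuity} this is a continuous function of the image of $x$ in $\widehat G$, and it vanishes at $1$.
Given $\delta>0$, choose $U$ on which it is at most $\delta$.
Then $\|(1-P_{w_1}\cdots P_{w_k})B\|^2\leq2\delta$, independently of $k$.
Pairing with $A^\dagger$ gives $|\zeta(M)-\lambda^{-k}\zeta(M[w])|\leq\sqrt{2\delta}\,\|A^\dagger\|$.
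\end{proof}

\section{Applications to the detection of manifolds}

We begin in dimension four, where we use the following theorem of Kreck \cite{Kreck}.
Two closed connected spin $4$-manifolds whose fundamental groups are identified with $\Delta$, and which represent the same class in $\Omega_4^{\Spin}(B\Delta)$, are stably diffeomorphic.
If their Euler characteristics agree, Lemma \ref{lem:cancel} shows that they are $\zeta$-equivalent for every $\zeta$.

\begin{proof}[Proof of Theorem \ref{thm:four}]
That (1) implies (2) is Example \ref{ex:gauge}.

Assume (2).
The Euler theory gives $\chi(M)=\chi(N)$.
By Fourier inversion in $\omega$, the manifolds $M$ and $N$ have the same number of pairs $(\sigma,\varphi)$ in each class of $\Omega_4^{\Spin}(BQ)$.
By induction on $|Q|$, the same is true if we only count pairs with $\varphi$ surjective.
Fix a spin structure on $M$ and write $\Pi=\widehat{\pi_1M}$ as the limit of a tower of finite quotients $Q_j$.
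For each $j$, consider the pairs $(\sigma,\varphi\colon\pi_1N\twoheadrightarrow Q_j)$ that represent the class of $M$.
They form a tower of non-empty finite sets.
An element of its limit is a spin structure on $N$ together with a surjection $\widehat{\pi_1N}\to\Pi$, for which the bordism classes agree over every $Q_j$.
By symmetry there is also a surjection $\Pi\to\widehat{\pi_1N}$.
Finitely generated profinite groups are Hopfian, so both are isomorphisms.
This proves (3).

Assume (3) and let $\zeta$ be normalized.
Choose an open normal subgroup $U\subset\Pi$ for which Lemma \ref{lem:finite} applies to both $M$ and $N$.
Let $w$ and $w'$ be tuples of the same length $k$ that generate the kernels of $\pi_1M\to\Pi/U$ and $\pi_1N\to\Pi/U$.
Then $M[w]$ and $N[w']$ have fundamental group $\Pi/U$, are spin bordant over $B(\Pi/U)$, and have the same Euler characteristic.
So $\zeta(M[w])=\zeta(N[w'])$, and hence $|\zeta(M)-\zeta(N)|<2\varepsilon$.
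As $\varepsilon$ was arbitrary, (1) follows.

For the last statement let $\zeta$ be arbitrary.
The discrete group $\Pi$ is a filtered colimit of finitely presented groups, and spin bordism commutes with this colimit.
Since $\pi_1M$ and $\pi_1N$ are finitely presented, their maps to $\Pi$ factor through a homomorphism $\Delta\to\Pi$ from a finitely presented group, in such a way that $M$ and $N$ are spin bordant over $B\Delta$.
Presenting $\Delta$ by adding finitely many generators and relators to $\pi_1M$, and likewise to $\pi_1N$, we obtain manifolds
\[
    M^+=\big(M\cs g(S^1\times S^3)\big)[w],\qquad N^+=\big(N\cs g'(S^1\times S^3)\big)[w']
\]
with fundamental group $\Delta$ that are spin bordant over $B\Delta$.
Let $k$ and $k'$ be the lengths of $w$ and $w'$.
After adding trivial entries we may assume that $k-g=k'-g'$, so that $\chi(M^+)=\chi(N^+)$.

For every $v\in\Delta^m$, the manifolds $M^+[v]$ and $N^+[v]$ are $\zeta$-equivalent by Kreck's theorem.
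By Theorem \ref{thm:continuity} it follows that
\begin{equation}\label{eq:agree}
    f^{M^+}_{L'}=f^{N^+}_{L'}\quad\text{on }\widehat\Delta^m,\text{ for all }L'\text{ and }m .
\end{equation}
The map $q\colon\widehat\Delta\to\Pi$ has a section $s$ given by $\Pi=\widehat{\pi_1M}\to\widehat\Delta$.
If $\delta_1,\dots,\delta_m$ generate $\Delta$, then $\ker q=\ncl v$ for $v_i=\delta_i^{-1}s(q(\delta_i))$.
Put $Y=M\cs g(S^1\times S^3)$ and lift $v$ to a tuple $\tilde v$ in $\widehat{\pi_1Y}$.
We have $f^{M^+}_{L'}(v)=f^Y_{L'}(w,\tilde v)$, because this holds for discrete $\tilde v$.
The quotient of $\widehat{\pi_1Y}$ by $\ncl{w,\tilde v}$ is $\Pi$.
So for $L'=L\cs(g+g')S$, Lemma \ref{lem:tietze} gives
\[
    f^{M^+}_{L'}(v)=\zeta\big(L\cs M\cs(k+m+g')S\big).
\]
In the same way $f^{N^+}_{L'}(v)=\zeta(L\cs N\cs(k'+m+g)S)$.
Since $k+g'=k'+g$, equation \eqref{eq:agree} and Lemma \ref{lem:cancel} show that $M$ and $N$ are $\zeta$-equivalent.
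\end{proof}

\begin{cor}
Suppose that $M$ and $N$ are spin null-bordant over the classifying spaces of their fundamental groups.
Then all reflection positive invariants agree on $M$ and $N$ if and only if $\chi(M)=\chi(N)$ and $\widehat{\pi_1M}\cong\widehat{\pi_1N}$.
\end{cor}

\begin{proof}
The conditions are necessary because (1) implies (3) in Theorem \ref{thm:four}.
They are sufficient by the last statement of that theorem, as both manifolds are null-bordant over $B\Pi$.
\end{proof}

We turn to dimension three.
The finiteness of the order of Dehn twists used below is standard; see \cite{AS}.

\begin{proof}[Proof of Theorem \ref{thm:three}]
Choose disjoint handlebodies $U_i\subset M$ of genus $4$ such that the framed push-off of $L_i$ is a non-separating curve $\gamma_i\subset\partial U_i$.
Put $\Sigma=\bigsqcup_i\partial U_i$, and let $T_i$ be the Dehn twist along $\gamma_i$.
With the appropriate choice of sign, the surgery in question is obtained by cutting along $\Sigma$ and regluing by $T_1^{n_1}\cdots T_k^{n_k}$.
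Its invariant is thus a matrix coefficient of this element on $\calH(\Sigma)$.

By Corollary \ref{cor:profinite}, it suffices to show that $T_i$ has finite order in every finite-dimensional unitary representation of $\Mod(\Sigma)$.
Cutting $\partial U_i$ along $\gamma_i$ gives a surface of genus $3$, whose mapping class group relative to the boundary is perfect \cite[Section 5.1]{FM}.
The image of this group in $\Mod(\Sigma)$ contains $T_i$ as a central element.
It therefore preserves each eigenspace of $T_i$ and acts there with determinant $1$.
So the eigenvalues of $T_i$ are roots of unity, which proves the first claim.

For the second claim let $M$ be connected.
It is obtained by Dehn surgery on a link in $S^3$.
By Myers' theorem \cite{Myers} and hyperbolization, we can add a component to this link so that its exterior $X$ is hyperbolic.
Both $S^3$ and $M$ are Dehn fillings of $X$.
Let $M_n$ be the result of $1/n!$-surgery on all the cores of the filling $M$.
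Since $n!\to0$ in $\widehat\Z$, the first claim gives $\zeta(M_n)\to\zeta(M)$.
On the other hand, the $M_n$ are fillings of $X$ along slopes that tend to infinity.
By Thurston's Dehn filling theorem \cite{Thurston}, they are eventually hyperbolic and their volumes converge to $\operatorname{Vol}X$.
Hence $\zeta(M)=f(\operatorname{Vol}X)$.
The same argument applies to the filling $S^3$, so $\zeta(M)=\zeta(S^3)$.
\end{proof}

\begin{rem}
The proof only uses that, for each cusped hyperbolic $X$, the values of $\zeta$ on the fillings of $X$ converge as the slopes tend to infinity.
No reflection positive invariant with this property distinguishes any two connected $3$-manifolds.
\end{rem}

Finally, the argument of Gripaios and Randal-Williams carries over to our setting.
Let $k\geq2$ and $W_g=\#^g(S^{2k-1}\times S^{2k-1})$.
A homotopy $(4k-1)$-sphere $E$ determines a diffeomorphism of $W_g$ supported in a disc.
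If $E$ bounds a parallelizable manifold and $g$ is large, then this diffeomorphism lies in every finite index subgroup of the finitely generated group $\Mod(W_g)$ \cite{KRW,GRW}.

\begin{cor}\label{cor:milnor}
Let $E$ be a homotopy $(4k-1)$-sphere, $k\geq2$, that bounds a parallelizable manifold.
Then $\zeta(M\cs E)=\zeta(M)$ for every reflection positive invariant $\zeta$ and every closed connected $M$.
\end{cor}

\begin{proof}
Finitely generated linear groups are residually finite, so the diffeomorphism above acts trivially in every finite-dimensional representation of $\Mod(W_g)$.
By Corollary \ref{cor:profinite} it acts trivially on $\calH(W_g)$.
Embed $W_g$ in a ball in $M$ so that it separates.
Cutting along it and regluing by this diffeomorphism, or its inverse, turns $M$ into $M\cs E$.
\end{proof}

\begin{rem}
The gap left in Theorem \ref{thm:four} is the difference between the bordism group of $\Pi$ as a discrete group and the limit of the bordism groups of its finite quotients.
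A bordism over a large finite quotient may require many surgeries, and without normalization we have no analogue of Lemma \ref{lem:finite} that is uniform in their number.
It would be interesting to know whether some reflection positive invariant can exploit this and separate two $4$-manifolds on which all finite gauge theories and the Euler theory agree.
\end{rem}

\end{document}
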